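\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\local}{\mathsf{LOCAL}}
\newcommand{\slocal}{\mathsf{SLOCAL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}

\title{The Optimal Locality of the Lov\'asz Local Lemma,\\ up to Symmetry Breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lov\'asz Local Lemma (LLL) with a polynomial criterion is complete for local problems of sublogarithmic randomized complexity on bounded degree graphs. Chang and Pettie conjectured that it is no harder than sinkless orientation, that is, that it takes $O(\log n)$ deterministic and $O(\log\log n)$ randomized rounds.

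We prove the sequential form of the conjecture: in the $\slocal$ model the LLL has deterministic locality $\Theta(\log\log n)$ and randomized locality $\Theta(\log\log\log n)$. This finishes the classification of sublogarithmic problems by their sequential locality. We also give a deterministic $O(\log n)$-round $\local$ algorithm which, on every bounded degree graph and for almost every assignment of identifiers, solves all instances. Hence the deterministic complexity in the Supported $\local$ model is $\Theta(\log n)$.

For worst-case identifiers the conjecture stays open. We reduce it to a clustering problem that does not involve the LLL.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{locally checkable problem (LCL)} asks for a labeling of a bounded degree graph, possibly with input labels, in which every neighborhood of a fixed radius belongs to a given finite list \cite{NS95}. On oriented paths these problems are fully classified, and randomness is of no use for them; see Greb\'ik and Rozho\v{n} \cite{GR21}. On general graphs randomness can give an exponential speedup. Below $\log n$ rounds, a single problem accounts for this: every LCL with an $o(\log n)$-round randomized algorithm reduces to the Lov\'asz Local Lemma \cite{CP19}. This paper is about the exact complexity of that problem.

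We first define it, then describe three models of local computation, and then state our results.

\begin{definition}[LLL instance]\label{def:lll}
Let $G$ be a graph of maximum degree at most $d$, where $d\ge2$. An \emph{instance on $G$} consists of independent random variables and of a \emph{bad event} for each node. Every event comes with a set of variables that determine it, and nodes whose events share a variable are adjacent. The instance has \emph{exponent $c$} if every bad event has probability at most $(d+1)^{-c}$. A \emph{solution} is an assignment of the variables under which no bad event holds.
\end{definition}

Solutions exist already for $c=2$ \cite{EL75}. Each node knows its own event and has to output the values of its variables. Throughout the paper $d$ is a constant. The basic example is \emph{sinkless orientation}: the variables are the directions of the edges, and the bad event at a node of degree $d$ says that all its edges point to it. For large $d$ this instance has a large exponent.

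\paragraph{Distributed Algorithms}
In the $\local$ model \cite{Lin92}, the output of a node after $t$ rounds is a function of its $t$-hop neighborhood. The neighborhood is labeled by unique identifiers or by random strings. Sinkless orientation needs $\Omega(\log\log n)$ randomized rounds \cite{BFH16} and $\Omega(\log n)$ deterministic rounds \cite{CKP19}.

Chang and Pettie \cite{CP19} conjectured that all instances with a large enough exponent can be solved in $O(\log\log n)$ randomized rounds. Equivalently, they can be solved in $O(\log n)$ deterministic rounds. This is known for tree-structured instances \cite{CHLPU20}. On general bounded degree graphs, a long line of work \cite{FG17,GHK18,RG20,GG24} gives $\widetilde O(\log^3 n)$ deterministic and $\poly(\log\log n)$ randomized rounds. Recently $\poly(\log\log n)$ rounds were achieved for unbounded degrees as well \cite{FGHMN26}.

\paragraph{Sequential Algorithms}
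A distributed algorithm faces two difficulties. Its nodes see only their surroundings, and they all decide at once. The $\slocal$ model of Ghaffari, Kuhn and Maus \cite{GKM17} keeps only the first one. The nodes decide one after another in an adversarial order, and each sees the earlier decisions within some radius, called the \emph{locality}.

Ghaffari, Harris and Kuhn \cite{GHK18} proved that sinkless orientation has deterministic locality $\Theta(\log\log n)$ and randomized locality $\Theta(\log\log\log n)$. For general instances, their derandomization theorem and the algorithms above give deterministic locality $\poly(\log\log n)$.

\paragraph{Fixed Networks}
One can also keep the decisions simultaneous and fix the network before the instance arrives. In the \emph{Supported} $\local$ model \cite{SS13}, all nodes know $G$ and its identifiers, but they learn about the events only by communication. Sinkless orientation still needs $\Omega(\log n)$ deterministic rounds \cite{BKK23}. Running a sequential algorithm along a precomputed network decomposition solves general instances in $\widetilde O(\log^2n)$ rounds.

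\subsection{Our Contribution}

We show that in the last two settings the general problem is exactly as hard as sinkless orientation. Identifiers are taken from $\{1,\dots,n^4\}$.

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and consider instances with exponent $22$ on $n$-node graphs.
\begin{enumerate}
\item They can be solved in the $\slocal$ model with deterministic locality $O(\log\log n)$, and with randomized locality $O(\log\log\log n)$.
\item There is a deterministic $O(\log n)$-round $\local$ algorithm with the following property. For every graph $G$ and all but a $1/n$ fraction of the assignments of identifiers to $G$, it solves every instance on $G$. In particular, $O(\log n)$ deterministic rounds suffice in the Supported $\local$ model.
\end{enumerate}
For $d\ge400$, all these bounds are optimal up to a constant factor.
\end{theorem}

In the second part the instance is chosen \emph{after} the identifiers. One therefore cannot just use them as the coins of a randomized algorithm.

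We do not prove the conjecture of Chang and Pettie itself. The only step that we cannot carry out with worst-case identifiers is the following one.

\begin{definition}[Sparse clustering]
Let $a\ge1$ be a constant. An \emph{$a$-sparse clustering} of an $n$-node graph is a partition of the nodes into clusters of weak diameter $O_a(\log n)$ such that every ball of radius $a\log\log n$ meets at most $\log^4n$ clusters.
\end{definition}

Such clusterings exist in every graph once $n$ is large (Lemma~\ref{lem:clustering}).

\begin{theorem}\label{thm:reduction}
Suppose that for all constants $a$ and $d$, an $a$-sparse clustering of graphs of maximum degree $d$ can be computed in $O(\log n)$ deterministic $\local$ rounds. Then the conjecture of Chang and Pettie holds with exponent $22$.
\end{theorem}

Together with the completeness of the LLL and the known gap theorems, Theorem~\ref{thm:main} gives a classification.

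\begin{corollary}[Classification of Sublogarithmic Problems]\label{cor:main}
Let $\Pi$ be an LCL with an $o(\log n)$-round randomized $\local$ algorithm on graphs of maximum degree $\Delta$. Then exactly one of the following holds.
\begin{itemize}
\item[(A)] $\Pi$ is solvable in $O(\log^*n)$ deterministic rounds, and it has $\slocal$ locality $O(1)$.
\item[(B)] The $\slocal$ locality of $\Pi$ is $\Theta(\log\log n)$ for deterministic algorithms and $\Theta(\log\log\log n)$ for randomized ones.
\end{itemize}
In both cases $\Pi$ is solvable in $O(\log n)$ deterministic Supported $\local$ rounds.
\end{corollary}

\paragraph{Relation to Earlier Techniques}
Our main tool is a greedy algorithm for the LLL on graphs whose balls are small (Theorem~\ref{thm:small}). In descriptive combinatorics, growth assumptions of this kind are known to give Borel solutions \cite{CGMPT16,BY24}. Those results do not bound the radius on which an output depends, and such a bound is what we need.

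The algorithm follows the iterated rounding of Beck and Fiala \cite{BF81}, with a spectral condition in place of their linear equations. We use a resolvent barrier in the spirit of \cite{BSS12}, and we find a direction of negative curvature by counting dimensions, as in \cite{BLV22,PV23}. Kathuria \cite{Kat26} recently obtained the discrepancy bound given by the local lemma through a potential-guided walk. Our invariant applies to arbitrary bounded instances after a reduction, and it has a certificate that can be checked and repaired locally. The other ingredients are credited where they are used.

\section{Warm-up: Linear Constraints}\label{sec:warmup}

Consider a set system in which every variable lies in at most $b$ sets. We want to choose values in $\{0,1\}$ so that every set is balanced up to an error $O(b)$. Following \cite{BF81}, start with all values equal to $1/2$. Call a variable \emph{floating} if its value is not yet $0$ or $1$. Keep a set exactly balanced for as long as it has more than $2b$ floating variables.

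Let $F$ be a set of floating variables, and suppose that at most $2|F|$ floating variables lie in sets that meet $F$. By double counting, fewer than $|F|$ of our equations involve $F$. So we can move the values on $F$, and nothing else, until one of them stops floating.

If balls grow slowly, then such an $F$ can be found close to any floating variable, by enlarging a ball around it until the number of floating variables fails to double. This gives a sequential algorithm of small locality. A set may be touched by very many moves, and this does no harm because every move preserves the invariant exactly.

\section{Intuition for the General Case}\label{sec:intuition}

For a general instance, the usual invariant says that every bad event has a small conditional probability. Fixing a group of variables worsens this bound for the events on the border of the group. Hence an event can be touched only a few times, while in a greedy process we have no control over this number. Imposing one equation per event is not an option either, since the events may far outnumber the variables.

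We first turn the instance into a CNF formula with long clauses. Each clause $A$ gets a \emph{mass} $m_A$, which is roughly a power of the probability that it ends up false. The invariant is an upper bound on the norm of the matrix $\sum_Am_A\one_A\one_A^{\top}$, indexed by the floating variables. Since the clauses are long, the trace of this matrix is small compared to its norm times its dimension. Thus few eigenvalues are large, and we need only one equation for each of them. Since the matrix is nonnegative, the norm bound is equivalent to a system of local inequalities. The argument of the warm-up then applies whenever balls of radius $R$ have at most $2^{\eta R}$ nodes, for a small constant $\eta$.

It remains to make the balls small. Random shattering leaves components of size $O(\log n)$, but checking this takes radius $\log n$. We need much less, namely that balls of radius $C\log\log n$ in the unsolved part have $\poly(\log n)$ nodes. This is checked in radius $O(\log\log n)$, so it is cheap to derandomize.

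\section{Definitions and Complexity classes}\label{sec:defs}

We write $\log$ for the binary logarithm and $B_G(v,r)$ for the ball of radius $r$ around $v$. The graph $G^r$ joins the nodes at distance at most $r$ in $G$. The \emph{weak diameter} of a set is its diameter in the metric of $G$. Algorithms know an upper bound $n$ on the number of nodes. We assume that $n$ is large, since otherwise every node can read its whole component. Randomized algorithms fail with probability at most $1/n$. Local computation is unrestricted.

\begin{definition}[Sequential algorithm]
A \emph{sequential algorithm of locality $r$} makes a constant number of passes over the nodes, each in an arbitrary order fixed in advance. When it visits $v$, it may read and change the memory of the nodes of $B_G(v,r)$.
\end{definition}

The definition of $\slocal$ allows one pass and writing only at the visited node. This changes the locality by at most a constant factor \cite[Section 2]{GKM17}. We use the following known results.

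\begin{fact}[\cite{Lin92}]\label{fact:linial}
Given a proper $K$-coloring of a graph of maximum degree $\Delta$, a proper coloring with $O(\Delta^2\log K)$ colors can be computed in one round, and one with $O(\Delta^2)$ colors in $O(\log^*K)$ rounds.
\end{fact}

By coloring $G^{2r}$ and visiting the color classes in turn, a sequential algorithm of locality $r$ can be run in
\begin{equation}\label{eq:simulation}
d^{O(r)}+O(r\log^*n)
\end{equation}
rounds of the $\local$ model.

\begin{fact}\label{fact:gaps}
Let $\Pi$ be an LCL on graphs of bounded degree.
\begin{enumerate}
\item \cite{CP19} If $\Pi$ has an $o(\log n)$-round randomized algorithm, then for every constant $c$ it reduces in $O(1)$ rounds to an instance with exponent $c$ on a constant power of the graph.
\item \cite{CKP19} Either $\Pi$ needs $\Omega(\log n)$ deterministic and $\Omega(\log\log n)$ randomized rounds, or it can be solved in $O(1)$ rounds from a greedy coloring of a constant power of the graph.
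\end{enumerate}
\end{fact}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Normal Form}

\begin{definition}
An instance is in \emph{normal form} if its variables are fair bits and every event has at most $D$ of them, where $D=D(d)$ is the constant from the next lemma. Every bit is \emph{owned} by one of the nodes whose event contains it.
\end{definition}

\begin{lemma}\label{lem:normal}
For a suitable $D(d)$, a sequential algorithm of constant locality reduces any instance with exponent $c$ to an instance in normal form on the same graph with exponent $c-1$.
\end{lemma}

\begin{proof}
Merge the variables that belong to the same set of events. Now every event has at most $2^d$ variables. Visit the variables one by one. For a variable $X$, consider the vector of conditional probabilities, given $X$, of the at most $d+1$ events containing it. The mean of this vector lies in the convex hull of its values. By Carath\'eodory's theorem, we can replace the law of $X$ by a law on at most $d+2$ values without changing the probability of any event.

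Choose $\gamma>0$ with $(1+\gamma)^{2^d}\le2$ and $b$ with $2^b\ge(d+2)/\gamma$. Multiply the probabilities of the values of $X$ by $1+\gamma$ and round them down to multiples of $2^{-b}$. Their sum is at least $1$, so we can decrease them to a law that is generated by $b$ fair bits. The probability of each event at most doubles. Put $D=b2^d$.
\end{proof}

\subsection{Loads and Local Moves}\label{subsec:loads}

Fix $\eps\in(0,1)$ and let $k$ be large in terms of $\eps$. In this subsection, $\Phi$ is a finite CNF formula in which every clause has exactly $k$ variables and every variable lies in at most $2^{(1-\eps)k}$ clauses. Put
\[
\theta=1-\frac\eps4,\qquad \delta=\frac\eps8,\qquad \kappa=2^{-\eps k/4},\qquad \mu=\frac{\eps k}{4\log(2/\delta)}.
\]
Let $z$ give each variable a value in $[0,1]$. For a clause $A$ and a variable $x\in A$, let $t_{A,x}=z_x$ if $x$ is negated in $A$, and $t_{A,x}=1-z_x$ otherwise. The clause is \emph{satisfied} if some $t_{A,x}$ is zero, and \emph{live} otherwise. Its \emph{mass} is
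\[
m_A(z)=\prod_{x\in A}\left(\frac{\delta+t_{A,x}}{1+\delta}\right)^{\theta}.
\]
A variable is \emph{floating} if $0<z_x<1$. We write $U$ for the set of floating variables and $U_A=U\cap A$.

\begin{definition}[Valid state]
A \emph{valid state} consists of $z$ and of a \emph{load} $\ell_{A,x}>0$ for every live clause $A$ and every $x\in U_A$, such that
\begin{itemize}
\item[(V1)] every live clause has $U_A\ne\emptyset$ and $m_A(z)\sum_{x\in U_A}1/\ell_{A,x}\le1$,
\item[(V2)] every $x\in U$ has $\sum_{A}\ell_{A,x}\le\kappa$, the sum being over the live clauses containing $x$.
\end{itemize}
\end{definition}

By (V1), a valid state without floating variables is a satisfying assignment.

\begin{claim}\label{cl:initial}
The values $z\equiv1/2$ and the loads $\ell_{A,x}=k\,m_A(z)$ form a valid state. In every valid state, every live clause has $|U_A|\ge\mu$.
\end{claim}

\begin{proof}
We have $(\delta+1/2)/(1+\delta)\le(1+\delta)/2\le2^{-(1-\eps/4)}$. So initially $m_A\le2^{-(1-\eps/2)k}$, and the loads at a variable sum to at most $k2^{-\eps k/2}\le\kappa$. Condition (V1) holds with equality.

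In any valid state, (V1) and (V2) give $m_A\le\kappa$ for a live clause $A$. A variable of $A$ contributes the factor $1$ to $m_A$ if it is not floating, and a factor at least $\delta/2$ if it is. Hence $(\delta/2)^{|U_A|}\le\kappa$.
\end{proof}

The next statement is our main technical result. It is proved in Appendix~\ref{app:move}.

\begin{theorem}[Local move]\label{thm:move}
Consider a valid state and a nonempty set $F\subseteq U$. Let $\fA$ be the set of live clauses meeting $F$, and let $W=F\cup\bigcup_{A\in\fA}U_A$. Suppose that
\[
|W|\le(1+\eps/32)|F|.
\]
Then, by changing only the values on $F$ and the loads of the clauses in $\fA$, we can reach a valid state in which some variable of $F$ is not floating.
\end{theorem}

\subsection{Small Balls imply a Greedy Solution}

\begin{theorem}\label{thm:small}
There is $\eta=\eta(d)>0$ with the following property. Let $R\ge1/\eta$, and let $G$ be a graph with $|B_G(v,R)|\le2^{\eta R}$ for all $v$. Then instances on $G$ in normal form with exponent $5$ are solved by a deterministic sequential algorithm of locality $O(R)$.
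\end{theorem}

\begin{proof}
We find a table of bits on which the resampling algorithm of Moser and Tardos stops quickly. As in \cite{MT10,CGH13}, it is enough to exclude the witness trees in a bounded range of sizes. Put $\eps=1/((d+1)D)$ and $k=(d+1)DL$, where the constant $L$ is so large that Section~\ref{subsec:loads} applies.

\paragraph{Witness trees}
A \emph{table} has a binary entry $(x,i)$ for each bit $x$ of the instance and each $0\le i\le(d+1)L$. Initially every bit takes its value from row $0$. \emph{Resampling} a node whose event holds moves each of its bits to the next row. The \emph{past} of a resampling consists of the resamplings from which it can be reached by a chronological chain whose consecutive members are at equal or adjacent nodes. It includes the resampling itself.

A \emph{witness tree} is a finite rooted tree labeled by nodes of $G$. The label of a child is equal or adjacent to the label of its parent, and labels at the same depth are distinct and nonadjacent. A vertex $w$ of the tree reads each bit $x$ of its label from the entry $(x,i)$, where $i$ is the number of deeper vertices whose label contains $x$. The tree \emph{occurs} in a table if every vertex reads values under which its event holds. Different vertices read different entries. So in a uniformly random table, a tree with $j$ vertices occurs with probability at most $(d+1)^{-5j}$. By \cite[Lemma 2.1 and its proof]{MT10}, a resampling whose past has size $j$ yields a witness tree with $j$ vertices that occurs.

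Call a table \emph{good} if no witness tree with between $L$ and $(d+1)L$ vertices occurs in it. Then every past has size less than $L$. Indeed, the past of a resampling at $v$ consists of itself and the pasts of the latest earlier resamplings at $v$ and at its neighbors. So the first past of size at least $L$ would have size at most $(d+1)L$.

Given a good table, make $L$ passes, and resample each visited node if its event holds. Suppose that $v$ is resampled in pass $j>1$. Then either $v$ was resampled in pass $j-1$, or a neighbor was resampled after the visit to $v$ in that pass. By induction on time, a resampling in pass $j$ has a past of size at least $j$. Hence nothing is resampled in pass $L$, which means that we have a solution.

\paragraph{The formula}
A witness tree with between $L$ and $(d+1)L$ vertices reads at most $k$ entries. Give it private dummy variables so that it has exactly $k$ variables. For each assignment of these under which the tree occurs, add to $\Phi$ the clause that excludes this assignment. A satisfying assignment of $\Phi$ gives a good table.

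There are at most $(e(d+1))^j$ witness trees with $j$ vertices and a given root label. If such a tree reads $(x,i)$, its root label is within distance $j$ of the owner of $x$, which leaves at most $(d+1)^j$ choices. So the number of clauses containing a given entry is at most
\[
2^k\sum_{j\ge L}\bigl(e(d+1)^{-3}\bigr)^j\le2^k\sum_{j\ge L}4^{-j}\le2^{k-L}=2^{(1-\eps)k}.
\]
The same bound holds for dummy variables.

Place each entry at the owner of its bit and each dummy variable at the root label of its tree. There is a constant $K=K(d)$ such that every node holds at most $K$ variables, and any two variables of a clause are at distance at most $K$.

\paragraph{Satisfying the formula}
Start from the state of Claim~\ref{cl:initial} and make one pass. Suppose that the visited node $v$ holds a floating variable. Let $F_j$ be the set of floating variables in $B_G(v,jK)$. There is $0\le j<\lfloor R/K\rfloor$ with $|F_{j+1}|\le(1+\eps/32)|F_j|$, because otherwise
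\[
(1+\eps/32)^{R/K-1}\le K2^{\eta R},
\]
which is false when $\eta$ is small and $R\ge1/\eta$. Apply Theorem~\ref{thm:move} to $F=F_j$, for which $W\subseteq F_{j+1}$. Repeat this until $v$ holds no floating variable. Every move reduces the number of floating variables and takes place within distance $O(R)$ of $v$. After the pass no variable is floating, so $\Phi$ is satisfied.
\end{proof}

\subsection{Shattering}\label{subsec:shattering}

We use the freezing procedure of \cite{Bec91,MR98,FG17}. Shattering arguments need some care \cite{GHMN26}, so we include a proof.

Take an instance in normal form with exponent $c\ge13$, and put $q=(d+1)^{7-c}$. Greedily color the bits with $O(1)$ colors so that the bits of each event get different colors. Let $X$ be an assignment of all the bits. Reveal the bits of $X$ one color class after another. A node becomes \emph{dangerous} when the conditional probability of its event, given the revealed bits, reaches $q$. From then on, its unrevealed bits are skipped. Let $H=H(X)$ be the subgraph induced by the nodes whose event contains a skipped bit. Whether $v\in H$ depends only on a neighborhood of $v$ of constant radius.

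\begin{lemma}\label{lem:shatter}
For every $X$, the revealed bits rule out all events outside $H$, and the skipped bits form an instance on $H$ in normal form with exponent $c-8$. If $X$ is uniformly random, then a given node lies in a component of $H$ with at least $N$ nodes with probability at most $2^{-\lfloor N/(d+1)^3\rfloor}$.
\end{lemma}

\begin{proof}
Revealing a fair bit at most doubles a conditional probability. So all conditional probabilities stay below $2q\le(d+1)^{8-c}<1$. This gives the first part.

Take $j$ distinct, pairwise nonadjacent nodes. The product of their conditional probabilities is a martingale, since each bit affects at most one factor. The factor of a dangerous node never changes again. By Markov's inequality, all $j$ nodes become dangerous with probability at most $(d+1)^{-7j}$.

Let $j=\lfloor N/(d+1)^3\rfloor$, and suppose that the component of $v$ has at least $N$ nodes. Starting from $v$, we can greedily pick $j$ of its nodes that are pairwise at distance at least $4$ in $G$ and form a connected set in $G^4$. There are at most $(e(d+1)^4)^j$ such sets. Each picked node is equal or adjacent to a dangerous node. These $j$ dangerous nodes are distinct and pairwise nonadjacent, and there are at most $(d+1)^j$ choices for them. So the probability is at most $(e(d+1)^{-2})^j\le2^{-j}$.
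\end{proof}

For parameters $r$ and $N$, let $E_v(r,N)$ be the event that $v\in H(X)$ and $|B_{H(X)}(v,r)|>N$. It depends only on the bits owned within distance $r+O(1)$ of $v$, and
\begin{equation}\label{eq:fat}
\Pr[E_v(r,N)]\le2^{-\lfloor N/(d+1)^3\rfloor}.
\end{equation}

\subsection{Sequential Algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
By Lemma~\ref{lem:normal} we may assume that the instance is in normal form with exponent $21$.

The deterministic algorithm needs only exponent $13$. Put
\[
N=(d+1)^3(\lceil\log n\rceil+1),\qquad R=\lceil\eta^{-1}\log N\rceil=O(\log\log n).
\]
By \eqref{eq:fat}, the expected number of nodes $v$ for which $E_v(R,N)$ holds is at most $1/2$. In one pass, every node fixes the part of $X$ that it owns so that the conditional expectation of this number does not increase, as in \cite{GHK18}. Only the events within distance $R+O(1)$ are affected, so this has locality $O(R)$. In the end none of these events holds. Thus all balls of radius $R$ in $H(X)$ have at most $N\le2^{\eta R}$ nodes, and Theorem~\ref{thm:small} solves the instance on $H(X)$.

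The randomized algorithm draws $X$ at random. By Lemma~\ref{lem:shatter}, with probability at least $1-1/n$ all components of $H(X)$ have at most $n'=O(\log n)$ nodes. The instance on them has exponent $13$. We run the deterministic algorithm on each component, with $n'$ in place of $n$. It makes no assumption on the range of the identifiers, and its locality is $O(\log\log n')$.
\end{proof}

\subsection{Distributed Algorithms}

\begin{proposition}\label{prop:given}
There is a constant $a=a(d)$ such that, given an $a$-sparse clustering, instances in normal form with exponent $13$ can be solved in $O(\log n)$ deterministic $\local$ rounds, for every assignment of identifiers.
\end{proposition}

We need a fast way to schedule the algorithm of Theorem~\ref{thm:small}. The next lemma is the construction of Awerbuch, Goldberg, Luby and Plotkin \cite{AGLP89}, stopped after a constant number of levels.

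\begin{lemma}\label{lem:schedule}
There is an absolute constant $J$ with the following property. Suppose that all balls of radius $J$ in a graph have at most $N$ nodes. Then in $O(N^{1/24}+\log^*n)$ rounds we can partition the graph into parts of weak diameter at most $J$, and color the parts with $O(N^{1/12})$ colors so that adjacent parts get different colors.
\end{lemma}

\begin{proof}
Let $h=24$ and $b=\lceil N^{1/h}\rceil$. Put $\rho_0=0$, $\rho_{i+1}=\rho_i+6h(2\rho_i+1)$ and $J=4\rho_h+2$. By Fact~\ref{fact:linial}, give the nodes $O(N^2)$ names so that nodes within distance $J$ have different names. If $N$ is bounded, singletons colored by their names suffice. So we may assume that names have $3h$ digits in base $b$.

At level $i$ we have disjoint \emph{active} parts. Each has at least $(b+1)^i$ nodes, all within distance $\rho_i$ of a center, and it takes the name of this center. At level $0$ the parts are singletons. Let $Q$ be the adjacency graph of the active parts. Parts that are adjacent in $Q^2$ have different names.

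The parts with at least $b$ neighbors in $Q$ are the \emph{candidates}. Go through the digit positions, and for each position go through the digit values in increasing order. A candidate with the current value withdraws if a remaining candidate adjacent to it in $Q^2$ has a smaller digit in this position. After a position is processed, adjacent remaining candidates agree in it, and every candidate that has just withdrawn is adjacent in $Q^2$ to a remaining one. So the final survivors are pairwise at distance at least $3$ in $Q$, and every candidate is within distance $6h$ of a survivor.

Every active part within distance $6h$ of a survivor joins a nearest survivor. This forms the parts of level $i+1$. Each of them contains a survivor together with all its neighbors, so the bounds on size and radius hold. The other active parts have fewer than $b$ neighbors in $Q$. We color them with $O(b^2)$ new colors by Fact~\ref{fact:linial}, and they stop being active.

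A level takes $O(b+\log^*n)$ rounds. No part is active at level $h$, since $(b+1)^h>N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:given}]
Put $N=\lceil\log^6n\rceil$ and $R=\lceil\eta^{-1}\log N\rceil$. Let $R'=O(R)$, $R'\ge R$, bound the locality in Theorem~\ref{thm:small}, and let $r=2JR'$. Then $r=O(\log\log n)$. Write $E_v=E_v(r,N)$. Choose $a$ so that $E_v$ depends only on the bits owned within distance $a\log\log n$ of $v$. Let $\mathcal C_v$ be the set of clusters that meet this ball, so $|\mathcal C_v|\le\log^4n$.

We first find $X$ for which no $E_v$ holds. That events meeting few clusters can be avoided is the idea behind \cite{FG17,BW23}, where the clusters take turns. Here they all have to decide at once.

\paragraph{A universal list of samples}
Let $\Lambda=\{1,\dots,n^3+1\}$. A \emph{list} assigns a string $T(i,\lambda)\in\{0,1\}^D$ to every identifier $i$ and every $\lambda\in\Lambda$. Each cluster will pick an index $\lambda$, and its node with identifier $i$ will take its bits of $X$ from $T(i,\lambda)$. Call a vector in $\Lambda^{\mathcal C_v}$ \emph{bad} if these choices make $E_v$ hold. Call two vectors \emph{disjoint} if they differ in every coordinate.

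We claim that there is a list, depending only on $n$ and $d$, for which no node of any input has more than $n^2$ pairwise disjoint bad vectors. Choose the list at random, and fix an input and a node $v$. Disjoint vectors use different strings of the list, so they are bad independently. By \eqref{eq:fat}, the probability that there are $n^2+1$ pairwise disjoint bad vectors is at most
\[
\Bigl(|\Lambda|^{\log^4n}\,2^{-\lfloor N/(d+1)^3\rfloor}\Bigr)^{n^2+1}\le2^{-n^2}.
\]
An input consists of the graph, the identifiers, the instance in normal form, the coloring of the bits and the clustering. There are $2^{O(n\log n)}$ inputs. A union bound over them, as in \cite{CKP19}, proves the claim. All nodes use the first such list.

\paragraph{Choosing the indices}
Every node $v$ computes a maximal family of pairwise disjoint bad vectors. It forbids to each cluster $C\in\mathcal C_v$ the indices that appear in coordinate $C$ of this family. At most $n^3$ indices are forbidden to any cluster. Every cluster picks its least allowed index. This takes $O(\log n)$ rounds. The resulting vector at $v$ is disjoint from all members of the family of $v$. By maximality it is not bad. So no $E_v$ holds.

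\paragraph{Finishing}
Now all balls of radius $r$ in $H=H(X)$ have at most $N\le2^{\eta R}$ nodes. Hence Theorem~\ref{thm:small} applies to $H$, and Lemma~\ref{lem:schedule} applies to $H^{2R'}$. Run each pass of the sequential algorithm color by color. Parts of one color are more than $2R'$ apart in $H$, so they can be processed simultaneously, each in $O(r)$ rounds. In total this takes $O(r(N^{1/12}+\log^*n))=o(\log n)$ rounds.
\end{proof}

The clustering comes from the exponential shifts of \cite{MPX13,MPVX15}.

\begin{lemma}\label{lem:clustering}
For every $a\ge1$ there is a deterministic $O(\log n)$-round algorithm that, on every graph, finds an $a$-sparse clustering for all but a $1/n$ fraction of the assignments of identifiers.
\end{lemma}

\begin{proof}
Let $Y_u=a\ln(n^4/\mathrm{ID}(u))$. Each node $v$ joins the node $u$ that maximizes $Y_u-\dist(u,v)$, with ties broken by identifiers. Since $0\le Y_u\le4a\ln n$, the running time and the weak diameters are $O(\log n)$.

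Put $\mathrm{ID}(u)=\lceil n^4Z_u\rceil$, where the $Z_u$ are independent and uniform in $(0,1]$. The variables $Y'_u=a\ln(1/Z_u)$ are exponential with mean $a$. With probability at least $1-n^{-2}$ all $Z_u$ are at least $n^{-3}$, and then $0\le Y'_u-Y_u\le1$ for all $u$. Fix $v$, and let $\rho=a\log\log n$. In this case, if the cluster of $u$ meets $B_G(v,\rho)$, then $Y'_u-\dist(u,v)$ is within $2\rho+1$ of the largest of these values.

Let $t=\lfloor\log^4n\rfloor$. Condition on the $(t+1)$-st largest value and on the set of the $t$ nodes with larger values. Their excesses over it are independent, and by memorylessness each dominates an exponential variable with mean $a$. So more than $t$ values are within $2\rho+1$ of the largest with probability at most
\[
\bigl(1-e^{-(2\rho+1)/a}\bigr)^t\le\exp\bigl(-t/(e\log^{2.9}n)\bigr)\le n^{-3}.
\]
Thus the algorithm fails with probability at most $2n^{-2}$. The identifiers are distinct with probability at least $1/2$, and conditioned on this they form a uniformly random assignment.
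\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
By \eqref{eq:simulation}, the normal form and the coloring of the bits are computed in $O(\log^*n)$ rounds. Now combine Lemma~\ref{lem:clustering} with Proposition~\ref{prop:given}. The clustering does not depend on the instance. In the Supported model, the nodes agree on an $a$-sparse clustering of $G$ without communication.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The deterministic bound follows from Lemma~\ref{lem:normal} and Proposition~\ref{prop:given}. For the randomized bound, pass to the normal form and shatter with a random $X$. With probability at least $1-1/n$, we are left with an instance with exponent $13$ on components of size $O(\log n)$.

Let $n'=\lceil\log^4n\rceil$, and let $t=O(\log\log n)$ be the deterministic running time for $n'$ nodes. The graph $H^{2t+2}$ has degree $O(\log n)$. One round of Fact~\ref{fact:linial} in this graph gives new identifiers from $\{1,\dots,n'\}$ that are distinct in every ball of radius $t+1$. Run the deterministic algorithm with them. The labeling of each such ball extends to distinct identifiers on the whole component, so the output is correct at every node.
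\end{proof}

\subsection{Lower Bounds and the Classification}

The following arguments are known \cite{GHK18,BKK23}. We recall them to check that they apply to exponent $22$. Let $d\ge400$ and $b=\lfloor d/2\rfloor$, so that $2^{-b}\le(d+1)^{-22}$.

\begin{proof}[Proof of optimality in Theorem~\ref{thm:main}]
Sinkless orientation has exponent $22$. By \eqref{eq:simulation} and the distributed lower bounds of \cite{BFH16,CKP19}, its sequential locality is $\Omega(\log\log n)$ for deterministic algorithms and $\Omega(\log\log\log n)$ for randomized ones.

For the second part we use a finite form of the games of Marks \cite{Mar16}. Fix a $2b$-regular graph of girth $\Omega(\log n)$ with any identifiers. The variables are the directions of the edges. An instance gives every node $w$ a set $S_w$ of $b$ incident edges, and forbids that they all point to $w$. Suppose that a $t$-round algorithm solves all these instances, where the girth exceeds $2t+6$.

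For an edge $uv$, let \emph{layer $i$ of $u$} consist of the nodes at distance $i$ from $u$ and $i+1$ from $v$, and symmetrically for $v$. Two players, $u$ and $v$, alternately choose the sets $S_w$ on their layers $0,1,\dots,t$. A player wins if the algorithm directs the edge towards the opponent. Write $u\to v$ if $u$ can win when moving second. If this fails, then $v$ can win when moving first, and so also when moving second. Hence $u\to v$ or $v\to u$ for every edge, and some node $v$ has $b$ neighbors $u_1,\dots,u_b$ with $u_j\to v$.

Let $S_v=\{u_1v,\dots,u_bv\}$. Once the sets within distance $i$ of $v$ are chosen, the winning strategy of each $u_j$ supplies its layer $i$. Choose the other sets at distance $i+1$ from $v$ arbitrarily. In the resulting instance all edges of $S_v$ point to $v$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The upper bounds follow from the first part of Fact~\ref{fact:gaps} and Theorem~\ref{thm:main}. By the second part of that fact, either (A) holds, or $\Pi$ needs $\Omega(\log n)$ deterministic and $\Omega(\log\log n)$ randomized rounds. In the latter case \eqref{eq:simulation} gives the lower bounds in (B).
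\end{proof}

\section{Open Problems}

\begin{enumerate}
\item Can sparse clusterings of bounded degree graphs be computed in $O(\log n)$ deterministic rounds for all identifiers? By Theorem~\ref{thm:reduction}, this would settle the conjecture of Chang and Pettie.
\item Does Theorem~\ref{thm:main} hold whenever the events have probability at most $1/(e(d+1))$?
\item How does the sequential locality depend on $d$?
\end{enumerate}

\appendix

\section{Proof of Theorem~\ref{thm:move}}\label{app:move}

Recall that $F$ is a nonempty set of floating variables, $\fA$ is the set of live clauses meeting $F$, and $W=F\cup\bigcup_{A\in\fA}U_A$ satisfies $|W\setminus F|\le\eps|F|/32$. If some $x\in F$ lies in no live clause, we put $z_x=0$ and are done. So assume that every $x\in F$ lies in a clause of $\fA$. We take $k$ so large that $\mu\ge4096/\eps^2$.

We translate the loads into a bound on the norm of a matrix, move the values on $F$ to the boundary of the cube while keeping this bound, and then translate back. Until the last step, the sets $\fA$, $W$ and $U_A$ refer to the given state.

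\paragraph{The matrix}
Put $c_y=\kappa$ for $y\in F$, and $c_y=\sum_{A\in\fA,\,y\in A}\ell_{A,y}$ for $y\in W\setminus F$. Then $0<c_y\le\kappa$. For $A\in\fA$, let $v_A\in\R^W$ have the entry $c_y^{-1/2}$ at each $y\in U_A$ and zeros elsewhere. For $\zeta\in[0,1]^F$, let $m_A(\zeta)$ be the mass of $A$ when the values on $F$ are replaced by $\zeta$, and define
\[
M(\zeta)=\sum_{A\in\fA}m_A(\zeta)\,v_Av_A^{\top}.
\]
This matrix is positive semidefinite, has nonnegative entries, and depends smoothly on $\zeta$. At the current values $\zeta_0$, the Cauchy--Schwarz inequality, (V1) and (V2) give
\[
w^{\top}M(\zeta_0)w\le\sum_{A\in\fA}m_A\Bigl(\sum_{y\in U_A}\frac1{\ell_{A,y}}\Bigr)\Bigl(\sum_{y\in U_A}\frac{\ell_{A,y}w_y^2}{c_y}\Bigr)\le\|w\|^2
\]
for all $w\in\R^W$. So $\|M(\zeta_0)\|\le1$.

\begin{claim}\label{cl:few}
Let $\lambda=\eps/32$. If $\|M(\zeta)\|\le2$, then at most $\eps|F|/16$ eigenvalues of $M(\zeta)$ exceed $\lambda$.
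\end{claim}

\begin{proof}
Testing $M(\zeta)$ on the vector $(\sqrt{c_y})_{y\in W}$ gives
\[
\sum_{A\in\fA}m_A|U_A|^2\le2\kappa|W|\le4\kappa|F|.
\]
By Claim~\ref{cl:initial} we have $|U_A|\ge\mu$. So the principal submatrix indexed by $F$ has trace at most $\kappa^{-1}\sum_Am_A|U_A|\le4|F|/\mu$. It therefore has at most $4|F|/(\mu\lambda)\le\eps|F|/32$ eigenvalues above $\lambda$. By interlacing, $M(\zeta)$ has at most $|W\setminus F|$ more.
\end{proof}

\paragraph{The barrier}
Fix $s\in(1,2]$. On the nonempty set of those $\zeta\in[0,1]^F$ with $\|M(\zeta)\|<s$, define
\[
\Psi(\zeta)=\one^{\top}(sI-M(\zeta))^{-1}\one .
\]
By the Perron--Frobenius theorem, the largest eigenvalue of $M(\zeta)$ has a nonnegative unit eigenvector. Its inner product with $\one$ is at least $1$, so $\Psi(\zeta)\ge1/(s-\|M(\zeta)\|)$. Hence the sublevel sets of $\Psi$ are compact, and $\Psi$ attains its minimum.

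\begin{claim}\label{cl:boundary}
Every minimizer of $\Psi$ has a coordinate equal to $0$ or $1$.
\end{claim}

\begin{proof}
Let $\zeta\in(0,1)^F$ be in the domain of $\Psi$. We find a direction $\xi\in\R^F$ in which the second derivative of $\Psi$ at $\zeta$ is negative. Primes denote derivatives in this direction.

The vector $u=(sI-M)^{-1}\one=\sum_{j\ge0}s^{-j-1}M^j\one$ has positive entries. Put
\[
\alpha_A=\langle v_A,u\rangle>0,\qquad\omega_A=m_A\alpha_A^2>0.
\]
For $x\in A\cap F$, let $\gamma_{A,x}=\partial\ln m_A/\partial\zeta_x=\pm\theta/(\delta+t_{A,x})$, and let $g_A(\xi)=\sum_{x\in A\cap F}\gamma_{A,x}\xi_x$. Then
\[
m_A'=m_A\,g_A(\xi),\qquad m_A''=m_A\Bigl(g_A(\xi)^2-\frac1\theta\sum_{x\in A\cap F}\gamma_{A,x}^2\xi_x^2\Bigr).
\]
Define the quadratic forms
\[
Q(\xi)=\sum_{A\in\fA}\omega_A\,g_A(\xi)^2,\qquad Q_0(\xi)=\sum_{A\in\fA}\omega_A\sum_{x\in A\cap F}\gamma_{A,x}^2\xi_x^2 .
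\]
Differentiating the inverse twice, and writing $f=M'u$, we get
\begin{equation}\label{eq:second}
\Psi''=u^{\top}M''u+2f^{\top}(sI-M)^{-1}f=Q(\xi)-\frac1\theta Q_0(\xi)+2f^{\top}(sI-M)^{-1}f.
\end{equation}

We restrict $\xi$ in two ways. First, $Q_0$ is the diagonal part of $Q$. It is positive definite, because every variable of $F$ lies in a clause of $\fA$. So the eigenvalues of $Q$ relative to $Q_0$ are nonnegative and sum to $|F|$. At most $|F|/(1+\eps/8)$ of them exceed $1+\eps/8$. Hence
\begin{equation}\label{eq:typical}
Q(\xi)\le(1+\eps/8)\,Q_0(\xi)
\end{equation}
holds on a subspace of dimension at least $\eps|F|/9$.

Second, $f$ depends linearly on $\xi$. We require that $f$ be orthogonal to all eigenvectors of $M$ with eigenvalue above $\lambda$. By Claim~\ref{cl:few}, these are at most $\eps|F|/16$ linear conditions. So some $\xi\ne0$ satisfies both them and \eqref{eq:typical}.

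Let $V$ be the matrix with columns $\sqrt{m_A}\,v_A$, so that $VV^{\top}=M$. Then $f=Vh$, where $h_A=\sqrt{m_A}\,\alpha_A\,g_A(\xi)$ and $\|h\|^2=Q(\xi)$. Let $P$ be the orthogonal projection onto the eigenvectors of $M$ with eigenvalue at most $\lambda$. Since $f=Pf$,
\[
\|f\|^2=\|PVh\|^2\le\|PMP\|\,\|h\|^2\le\lambda Q(\xi),
\]
and therefore
\[
2f^{\top}(sI-M)^{-1}f\le\frac{2\lambda}{1-\lambda}\,Q(\xi)\le\frac\eps8\,Q(\xi).
\]
With \eqref{eq:second} and \eqref{eq:typical} this gives
\[
\Psi''\le\Bigl((1+\eps/8)^2-\frac1{1-\eps/4}\Bigr)Q_0(\xi)<0 .\qedhere
\]
\end{proof}

Let $s$ decrease to $1$. By Claim~\ref{cl:boundary} and compactness, there is $\zeta\in[0,1]^F$ that has a coordinate in $\{0,1\}$ and satisfies $\|M(\zeta)\|\le1$. These are the new values on $F$.

\paragraph{The new loads}
Apply the Perron--Frobenius theorem to each irreducible block of $M(\zeta)$. We get a vector $u$ with positive entries such that $M(\zeta)u\le u$ coordinatewise. For $A\in\fA$ and $y\in U_A$, define
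\[
\ell'_{A,y}=m_A(\zeta)\,\langle v_A,u\rangle\,\frac{\sqrt{c_y}}{u_y}>0 .
\]
Then
\[
m_A(\zeta)\sum_{y\in U_A}\frac1{\ell'_{A,y}}=1
\qquad\text{and}\qquad
\sum_{A\in\fA,\,y\in A}\ell'_{A,y}=c_y\,\frac{(M(\zeta)u)_y}{u_y}\le c_y .
\]
The total load is thus at most $\kappa$ at each variable of $F$, and it has not increased at any other variable. So (V2) holds.

Finally, discard the loads of the clauses that are now satisfied, and the loads at the variables that are no longer floating. This only decreases the sums in (V1) and (V2). A clause of $\fA$ that is still live has $m_A(\zeta)\le\kappa<1$ by the last display, so it still has a floating variable. The live clauses outside $\fA$ are unaffected. Hence the new state is valid. \qed

\end{document}
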